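\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ass}[prop]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norme}[1]{\lVert#1\rVert}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
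\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Exact controllability of the multi-dimensional compressible Euler equations, uniformly in the Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the full compressible Euler system, on a closed manifold of dimension $d\geq2$, is locally exactly controllable near a state of rest in $H^s$, $s>d/2+1$. The controls are supported in a fixed open set satisfying the geometric control condition. The data may carry vorticity and entropy, on which the linearized system cannot act. For isentropic flows and a connected control set, a force suffices. Our bound on the trajectory is optimal and independent of the Mach number, so that data of any size can be controlled in any time when the Mach number is small. The proof has two steps. First, we control the irrotational flows by a commutator estimate for the Gramian of the wave equation. Secondly, we make the gas follow slow flows of its incompressible limit. Seen from the particles, the control set then sweeps the whole manifold, and the vorticity and the entropy can be erased in finitely many operations.
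\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{The compressible Euler system}

Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\geq 2$. Flat tori and spheres are the main examples. The density $\rho$, the velocity $u$ and the specific entropy $S$ of an inviscid gas filling $M$ solve
\begin{equation}\label{eq:euler}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_tu+\nabla_uu+\rho^{-1}\nabla P(\rho,S)=0,\qquad
\partial_tS+u\cdot\nabla S=0 .
\end{equation}
Here $\nabla_u$ is the covariant derivative, equal to $u\cdot\nabla$ in the flat case. The pressure law $P$ is smooth on $(0,\infty)\times\R$, with $\partial_\rho P>0$. For constant $S$ one obtains the isentropic system, which includes the shallow water equations.

Every constant state with $u=0$ is an equilibrium. We fix one, and choose the units so that it is $(\rho,u,S)=(1,0,0)$ and $\partial_\rho P(1,0)=1$. We write $W=(\rho-1,u,S)$. If $q$ denotes the variation of the pressure, the linearized system is
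\begin{equation}\label{eq:acoustic}
\partial_tq+\dv u=0,\qquad \partial_tu+\nabla q=0,\qquad \partial_tS=0 .
\end{equation}
Thus $q$ solves the wave equation, while the vorticity and the entropy solve ODEs and do not propagate.

The purpose of this paper is to prove the exact controllability of
\begin{equation}\label{eq:controlled}
\begin{cases}
\partial_t\rho+\dv(\rho u)=h_1 &\text{in }(0,T)\times M,\\
\partial_tu+\nabla_uu+\rho^{-1}\nabla P(\rho,S)=h_2&\text{in }(0,T)\times M,\\
\partial_tS+u\cdot\nabla S=h_3&\text{in }(0,T)\times M.
\end{cases}
\end{equation}
The \emph{state} is $W$. The \emph{control} $h=(h_1,h_2,h_3)$ consists of a mass source, a force and a heat source, supported in a fixed open set $\omega\subset M$.

We also consider slow flows. For a Mach number $\eps>0$, put $W(t)=\eps\,(a,v,\theta)(\eps t)$. In the new time variable, and with $\rho=1+\eps a$, system \eqref{eq:controlled} becomes
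\begin{equation}\label{eq:mach}
\partial_t\rho+\dv(\rho v)=k_1,\qquad
\partial_tv+\nabla_vv+\frac{\nabla P(\rho,\eps\theta)}{\eps^2\rho}=k_2,\qquad
\partial_t\theta+v\cdot\nabla\theta=k_3 .
\end{equation}
The speed of sound is now $1/\eps$. Without controls, the formal limit $\eps\to0$ is the incompressible Euler system, whose pressure is a nonlocal function of the velocity.

\subsection{Main results}

We fix $s>d/2+1$ and write $\norme{\cdot}_r$ for the $H^r$ norm. Our hypothesis on $\omega$ is the geometric control condition of \cite{RT74,BLR92}.

\begin{ass}\label{ass:gcc}
There is $L>0$ such that every geodesic segment of length $L$ meets $\omega$.
\end{ass}

It holds for any neighbourhood of the coordinate hyperplanes of a torus, and for any neighbourhood of the equator of a sphere. Our first result is the following.

\begin{thm}\label{th:main1}
Under Assumption \ref{ass:gcc}, there are $T_0,\delta,C>0$ with the following property. Let $T\geq T_0$ and let $W_j=(\rho_j-1,u_j,S_j)\in H^s$, $j=0,1$, satisfy $\norme{W_0}_s+\norme{W_1}_s\leq\delta$. Then there are a control $h\in C([0,T];H^{s-1})$, compactly supported in $(0,T)\times\omega$, and a solution $W\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ of \eqref{eq:controlled} such that
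\[
W(0)=W_0,\qquad W(T)=W_1,
\]
and
\begin{equation}\label{eq:bound}
\sup_{[0,T]}\big(\norme{W}_s+\norme{h}_{s-1}\big)+\int_0^T\norme{(h_2,h_3)}_{s-1}\dd t\leq C\Big(\norme{W_0}_s+\norme{W_1}_s+\frac1T\Big).
\end{equation}
Moreover, one can require either or both of the following.
\begin{enumerate}
\item[a)] If $S_0=S_1=0$, then $S\equiv0$ and $h_3=0$.
\item[b)] If $\omega$ is connected and $\int_M\rho_0=\int_M\rho_1=|M|$, then $h_1=0$.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:main1}
Several comments are in order.
\begin{itemize}
\item For given $W_0$ and $h$, the solution is unique in the stated class, by the $L^2$ energy estimate. The value $s>d/2+1$ is that of the classical Cauchy theory, and the state loses no derivative.

\item The result is nonlinear in nature. If $\overline\omega\neq M$, system \eqref{eq:acoustic} is not even approximately controllable, since the vorticity and the entropy are frozen outside $\omega$.

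\item The term $1/T$ in \eqref{eq:bound} is optimal. Suppose that $x\notin\overline\omega$, $S_0(x)\neq0$ and $S_1=0$. The particle starting at $x$ keeps its entropy until it reaches $\overline\omega$. Hence $T\sup|u|\geq\dist(x,\omega)$, however small $W_0$ is.

\item Boundary control is included. Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. Place it in a closed cube inside a large torus, let $\omega$ be the complement of the cube, and extend the data. We obtain that any two small states in $H^s(\Omega)$ are joined by a solution of \eqref{eq:euler} in $(0,T)\times\Omega$. The control is its trace on $\partial\Omega$.

\item To our knowledge, Theorem \ref{th:main1} is the first exact controllability result for compressible Euler flows with vorticity or entropy in dimension $d\geq2$. In dimension one, see \cite{LR03,CGW09} for classical solutions and \cite{Gla07,Gla14} for entropy solutions. In dimension three, Nersisyan \cite{Ner11} proved approximate controllability, with a finite-dimensional force acting on the whole torus. Scalar quasilinear wave equations, which correspond to irrotational isentropic flows, are treated in \cite{ZL07,Yao10} under multiplier-type conditions. For viscous gases, where Carleman estimates for parabolic equations are available, see \cite{EGG16,Mol19}.
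\end{itemize}
\end{rmk}

Estimate \eqref{eq:bound} is invariant under the scaling that leads to \eqref{eq:mach}. This gives a result for large data and short times.

\begin{thm}\label{th:main2}
Under Assumption \ref{ass:gcc}, let $T_0,\delta,C$ be as in Theorem \ref{th:main1}. Let $T>0$ and $R>0$ be arbitrary, and let $0<\eps\leq\min(T/T_0,\delta/R)$. Any two states $(a_j,v_j,\theta_j)\in H^s$, $j=0,1$, the sum of whose norms is at most $R$, are joined in time $T$ by a solution of \eqref{eq:mach} with controls supported in $\omega$ and
\[
\sup_{[0,T]}\big(\norme{(a,v,\theta)}_s+\norme{k_1}_{s-1}\big)+\int_0^T\norme{(k_2,k_3)}_{s-1}\dd t\leq C\Big(R+\frac1T\Big).
\]
Statements a) and b) remain valid.
\end{thm}

\begin{rmk}
We add two comments on Theorem \ref{th:main2}.
\begin{itemize}
\item The bound does not depend on $\eps$. The data need not be well prepared: they may contain sound waves of size $R$.
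\item Coron \cite{Cor96} and Glass \cite{Gla00} proved that the incompressible Euler equations are globally controllable in arbitrarily short time. Theorem \ref{th:main2} shows that, under Assumption \ref{ass:gcc}, this property holds as soon as the speed of sound is large enough.
\end{itemize}
\end{rmk}

\subsection{Strategy of the proof}

The guiding idea comes from the work of Hern\'andez-Santamar\'ia and Le Balc'h \cite{HSLB20} on the nonlocal Gray-Scott model. They study an ODE coupled to a component with large diffusion. The ODE is controlled from a support that sweeps the domain, as in \cite{MRR13,CRZ14}. The estimates are made uniform in the large parameter, and this links the local system to its nonlocal limit.

System \eqref{eq:mach} has the same structure. The vorticity and the entropy form the ODE, sound is the fast component, and the nonlocal limit is the incompressible system. We use the link in the opposite direction, from the limit to the local system, and we use it to create the motion of the support. Indeed, the limit system has flows along which the fixed set $\omega$, seen from the particles, sweeps $M$. These are the flows of Coron's return method \cite{Cor96,CF96}.

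Two difficulties appear. These flows do not solve \eqref{eq:controlled}. Also, a flow of speed $\nu$ needs a time of order $1/\nu$ to sweep $M$, which is the time at which waves of amplitude $\nu$ may form shocks. The steps of the proof are as follows.
\begin{itemize}
\item We control the small \emph{potential states}, those with $S=0$ and $u$ a gradient. We freeze the coefficients, as in \cite{ABH18,Zhu20}, and use the pseudodifferential structure of the Gramian of the wave equation, found by Dehman and Lebeau \cite{DL09}. This Gramian commutes with the quasilinear terms up to a small bounded operator. See Section \ref{sec:potential}.
\item We show that the gas follows a slow sweeping flow during the whole sweep, with constants independent of $\nu$. The estimate is of the kind used by Klainerman and Majda \cite{KM81}. See Section \ref{sec:stability}.
\item Whenever a patch of gas is in $\omega$, we erase its vorticity and its entropy, in the spirit of \cite{Gla00}. We keep track of the region where the velocity has a single-valued potential. This removes all the circulations and costs no derivative. After finitely many operations the state is exactly potential, so that we never have to control the linearization around the sweeping flow. See Section \ref{sec:sweep}.
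\item We conclude by time reversal, and convert the mass source into a force. See Section \ref{sec:end}.
\end{itemize}

\section{Null-controllability of the potential flows}\label{sec:potential}

We use $\norme{w}_r=\norme{\Lambda^rw}_{L^2}$ with $\Lambda=(1-\Delta)^{1/2}$, where $-\Delta$ is the Hodge Laplacian on functions and on vector fields. Then $\Lambda$ commutes with the gradient and the divergence. We denote by $\Psi^m$ the classical pseudodifferential operators of order $m$. The standard results that we quote are stated in Appendix \ref{app:tools}.

A \emph{controlled trajectory} on $[t_0,t_1]$ is a solution $W\in\bigcap_{j=0}^2C^j([t_0,t_1];H^{s-j})$ of \eqref{eq:controlled} whose control is compactly supported in $(t_0,t_1)\times\omega$. We set
\[
|W(t)|_s=\sum_{j=0}^2\norme{\partial_t^jW(t)}_{s-j}.
\]
When this quantity is small, the equations give
\begin{equation}\label{eq:hW}
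\norme{h(t)}_{s-1}+\norme{\partial_th(t)}_{s-2}\leq C|W(t)|_s .
\end{equation}
Controlled trajectories with matching endpoints can be concatenated. They can also be reversed, by $(\rho,u,S)(t)\mapsto(\rho,-u,S)(-t)$.

This section proves the following result.

\begin{prop}\label{prop:potential}
Under Assumption \ref{ass:gcc}, there are $T_1,\delta_1,C>0$ and a compact set $K_1\subset\omega$ such that every potential state $W_0$ with $\norme{W_0}_s\leq\delta_1$ is joined to $0$ by a controlled trajectory on $[0,T_1]$ with
\[
S\equiv0,\qquad h_2=h_3=0,\qquad \supp h_1(t)\subset K_1,\qquad |W(t)|_s\leq C\norme{W_0}_s .
\]
\end{prop}

\subsection{Change of unknown and linearized system}

Let $S=0$. Put $c=\partial_\rho P(\rho,0)^{1/2}$ and $\sigma=\int_1^\rho c(r)r^{-1}\dd r$. We regard $c$ as a function of $\sigma$, so that $c(0)=1$. With $f=ch_1/\rho$, the system reads
\begin{equation}\label{eq:sigma}
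\partial_t\sigma+u\cdot\nabla\sigma+c\dv u=f,\qquad \partial_tu+\nabla_uu+c\nabla\sigma=0 .
\end{equation}

Let $D=\sqrt{-\Delta}\in\Psi^1$ on functions, and let $D^{-1}$ be its inverse, extended by $0$ on constants. Set $\cR=\nabla D^{-1}\in\Psi^0$. Then $\cR^*\cR$ removes the mean of a function, and $\cR\cR^*$ is the orthogonal projection onto gradients. Also $\dv\cR=-D$ and $\cR^*\nabla=D$. A gradient field is $u=\cR\psi$ for a unique $\psi$ with zero mean. Our unknown is
\[
z=\sigma+i\psi\in Z^s:=\Big\{z\in H^s(M;\mathbb C):\int_M\im z=0\Big\},
\]
and $Z^s$ is regarded as a real Hilbert space.

For small $\zeta\in Z^s$, let $u_\zeta=\cR\im\zeta$ and $b_\zeta=c(\re\zeta)-1$. Define the real-linear operator
\[
L_\zeta z=u_\zeta\cdot\nabla\sigma-b_\zeta D\psi+i\cR^*\big(\nabla_{u_\zeta}\cR\psi+b_\zeta\nabla\sigma\big).
\]
When $u$ is a gradient, so is $\nabla_uu+c\nabla\sigma$. Therefore \eqref{eq:sigma}, restricted to gradient fields, is equivalent to
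\begin{equation}\label{eq:z}
\partial_tz+iDz+L_zz=f,\qquad f\text{ real-valued}.
\end{equation}
We have
\begin{equation}\label{eq:Lsplit}
L_\zeta=u_\zeta\cdot\nabla+ib_\zeta D+N_\zeta,\qquad
N_\zeta z=i[\cR^*,\nabla_{u_\zeta}]\cR\psi+i[\cR^*,b_\zeta]\nabla\sigma .
\end{equation}
By Lemma \ref{lem:comm} and the product rules,
\begin{equation}\label{eq:Lbounds}
\norme{N_\zeta}_{H^s\to H^s}+\norme{L_\zeta}_{H^s\to H^{s-1}}+\norme{L_\zeta}_{H^{s+1}\to H^s}\leq C\norme{\zeta}_s .
\end{equation}

Put $T_1=L+3$. For a small $r>0$, to be fixed later, let
\[
\cK=\big\{\zeta\in C([0,T_1];Z^0):\ \norme{\zeta(t)}_s\leq r,\ \ \norme{\zeta(t)-\zeta(t')}_{s-1}\leq|t-t'|\ \text{ for all }t,t'\big\}.
\]
This set is convex and compact in $C([0,T_1];Z^0)$. For $\zeta\in\cK$ we consider the linear equation
\begin{equation}\label{eq:lin}
\partial_tz+iDz+L_{\zeta(t)}z=F .
\end{equation}
With $w=\cR\psi$, an integration by parts gives
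\[
|\re\langle L_\zeta z,z\rangle|=\Big|\int_M\big(\sigma\,u_\zeta\cdot\nabla\sigma+w\cdot\nabla_{u_\zeta}w+b_\zeta\dv(\sigma w)\big)\Big|\leq C\norme{\zeta}_s\norme{z}_0^2 .
\]
Since $\Lambda$ commutes with $D$, $\cR$ and $\cR^*$, Lemma \ref{lem:comm} also gives $\norme{[\Lambda^s,L_\zeta]z}_0\leq C\norme{\zeta}_s\norme{z}_s$. These are the usual estimates for a symmetric hyperbolic system. By Galerkin approximation, \eqref{eq:lin} is well posed in $C([0,T_1];Z^s)$, in both directions of time. Its evolution operator $\cS_\zeta(t,t')$ is bounded on $Z^s$, uniformly in $\zeta\in\cK$ and $t,t'\in[0,T_1]$.

\subsection{Observability and structure of the Gramian}

By compactness, some open set $\omega'\Subset\omega$ meets every geodesic segment of length $L$. Fix a real function $\chi\in C_c^\infty((0,T_1)\times\omega)$ equal to $1$ on $[1,L+2]\times\omega'$. Define
\[
B(t)z=\chi(t)^2\re z,\qquad G(t)=\int_t^{T_1}e^{i(t'-t)D}B(t')e^{-i(t'-t)D}\dd t' .
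\]
The operator $G(t)$ is real-linear and preserves each $Z^m$. It satisfies
\begin{equation}\label{eq:G}
\partial_tG+[iD,G]=-B,\qquad G(T_1)=0 .
\end{equation}

\begin{lem}\label{lem:gramian}
The operator $G(0)$ is an isomorphism of $Z^s$. For all $t\in[0,T_1]$ and all small $\zeta\in Z^s$,
\begin{equation}\label{eq:Gcomm}
\norme{[L_\zeta,G(t)]}_{Z^s\to Z^s}\leq C\norme{\zeta}_s .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: Decomposition.} Let $E(t,\tau)=e^{i\tau D}\chi(t+\tau)^2e^{-i\tau D}$. By Egorov's theorem, this is a smooth family in $\Psi^0$. Writing $2\re z=z+\bar z$, we get $G=G_1+G_2$, where
\[
G_1(t)z=\frac12\int_0^{T_1-t}E(t,\tau)z\dd\tau,\qquad
G_2(t)z=\frac12\int_0^{T_1-t}E(t,\tau)e^{2i\tau D}\bar z\dd\tau .
\]
The family $G_1(t)$ is complex-linear and bounded in $\Psi^0$. The principal symbol of $G_1(0)$ is $\frac12\int_0^{T_1}\chi(\tau,\gamma(\tau))^2\dd\tau$, where $\gamma$ is the corresponding geodesic with unit speed. It is positive, so $G_1(0)$ is elliptic.

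On functions with zero mean, $e^{2i\tau D}=\partial_\tau\big((2i)^{-1}D^{-1}e^{2i\tau D}\big)$. An integration by parts in $\tau$ shows that $G_2(t):H^m\to H^{m+1}$ is bounded for every $m$, uniformly in $t$.

\emph{Step 2: Invertibility.} Let $y\in Z^0$. The function $\sigma=\re(e^{-itD}y)$ solves the wave equation with data $(\re y,D\im y)$. Since $\im y$ has zero mean, Lemma \ref{lem:obs} gives
\[
\re\langle G(0)y,y\rangle=\int_0^{T_1}\norme{\chi\sigma}_0^2\dd t\geq C^{-1}\norme{y}_0^2 .
\]
Hence $G(0)$ is invertible on $Z^0$. If $G(0)y\in H^s$ and $y\in H^m$, then $G_1(0)y\in H^{\min(s,m+1)}$. By ellipticity, $y\in H^{\min(s,m+1)}$. Iterating, we find $y\in Z^s$. So $G(0)$ is a bounded bijection of $Z^s$.

\emph{Step 3: The commutator.} By \eqref{eq:Lbounds}, the products $L_\zeta G_2$, $G_2L_\zeta$, $N_\zeta G_1$ and $G_1N_\zeta$ all have norm at most $C\norme{\zeta}_s$ on $H^s$. In view of \eqref{eq:Lsplit}, it remains to bound
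\[
[G_1,u_\zeta\cdot\nabla+ib_\zeta D]=[G_1,u_\zeta\cdot\nabla]+i[G_1,b_\zeta]D+ib_\zeta[G_1,D].
\]
The first two terms are covered by Lemma \ref{lem:comm}. For the third, $[G_1,D]\in\Psi^0$ and $H^s$ is an algebra.
\end{proof}

\subsection{Null-controllability despite variable coefficients}

\begin{prop}\label{prop:linear}
If $r$ is small enough, then for all $\zeta\in\cK$ and $z_0\in Z^s$ there is a unique pair $(z,w)\in C([0,T_1];Z^s)^2$ such that
\begin{equation}\label{eq:pair}
\begin{cases}
(\partial_t+iD+L_\zeta)w=0,\\
(\partial_t+iD+L_\zeta)z=-Bw,\\
z(0)=z_0,\qquad z(T_1)=0.
\end{cases}
\end{equation}
It satisfies $\norme{(z,w)(t)}_s+\norme{\partial_t(z,w)(t)}_{s-1}\leq C\norme{z_0}_s$, with $C$ independent of $\zeta$.
\end{prop}

\begin{proof}
The first equation means that $w(t)=\cS_\zeta(t,0)y$ for some $y\in Z^s$. By Duhamel's formula, the other conditions amount to
\[
\Gamma_\zeta y=z_0,\qquad \Gamma_\zeta:=\int_0^{T_1}\cS_\zeta(0,t)B(t)\cS_\zeta(t,0)\dd t .
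\]
By \eqref{eq:G}, the function $Gw$ satisfies
\[
(\partial_t+iD+L_\zeta)(Gw)=-Bw+[L_\zeta,G]w .
\]
It equals $G(0)y$ at $t=0$ and vanishes at $t=T_1$. A second use of Duhamel's formula gives
\[
\Gamma_\zeta=G(0)+\int_0^{T_1}\cS_\zeta(0,t)[L_{\zeta(t)},G(t)]\cS_\zeta(t,0)\dd t .
\]
By \eqref{eq:Gcomm}, $\norme{\Gamma_\zeta-G(0)}_{Z^s\to Z^s}\leq Cr$. For small $r$, the operator $\Gamma_\zeta$ therefore has a uniformly bounded inverse. The estimates follow from the bound on $\cS_\zeta$ and from the equations.
\end{proof}

\subsection{A fixed point argument}

\begin{proof}[Proof of Proposition \ref{prop:potential}]
Let $z_0$ correspond to $W_0$, so that $\norme{z_0}_s\leq C\norme{W_0}_s$. If $\delta_1$ is small, the map $\zeta\mapsto z$ given by Proposition \ref{prop:linear} sends $\cK$ into itself.

This map is continuous. Indeed, let $\zeta_n\to\zeta$ in $\cK$. By interpolation, the convergence holds in $C([0,T_1];H^{s'})$ for all $s'<s$. The pairs $(z_n,w_n)$ are relatively compact in these spaces and bounded in $L^\infty(0,T_1;Z^s)^2$. Every limit point solves \eqref{eq:pair} for $\zeta$, with initial values in $Z^s$. By uniqueness, the whole sequence converges to the solution of \eqref{eq:pair}.

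Schauder's theorem gives a fixed point $z$. It solves \eqref{eq:z} with
\[
f=-\chi^2\re w\in C([0,T_1];H^s)\cap C^1([0,T_1];H^{s-1}).
\]
We return to $(\rho,u)$ and set $h_1=\rho f/c$. Differentiating \eqref{eq:sigma} in time gives the regularity of $\partial_t^2W$ and the bound on $|W|_s$.
\end{proof}

\section{Proof of the controllability results}

In Sections \ref{sec:stability} and \ref{sec:sweep}, $\omega$ is an arbitrary nonempty open set. Assumption \ref{ass:gcc} is not used there.

\subsection{A uniform estimate around slow sweeping flows}\label{sec:stability}

By Lemma \ref{lem:coron} and compactness, we can find a covering of $M$ by small geodesic balls $B(x_i,r_i)$, $1\leq i\leq n$, and functions $\phi_i\in C_c^\infty((0,1)\times M)$, with the following properties. Each $\Delta\phi_i$ is supported in $(0,1)\times\omega$. The flow $\Phi_i$ of $\nabla\phi_i$ from time $0$ to time $1$ satisfies
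\begin{equation}\label{eq:visit}
\Phi_i\big(\overline{B(x_i,2r_i)}\big)\subset\omega .
\end{equation}
We run each flow forwards and then backwards. That is, we define $\phi$ on $[0,2n]\times M$ by
\[
\phi(\tau)=\phi_i(\tau-2i+2)\ \text{ on }[2i-2,2i-1],\qquad \phi(\tau)=-\phi_i(2i-\tau)\ \text{ on }[2i-1,2i].
\]
The function $\phi$ is smooth and vanishes for $\tau$ near every integer. The flow of $\nabla\phi$ from time $0$ to time $2i-1$ is $\Phi_i$. Hence every particle visits $\omega$.

For small $\nu>0$, we drive the gas on $[0,2n/\nu]$ with the mass source
\begin{equation}\label{eq:source}
h^\nu(t)=\big(\nu\Delta\phi(\nu t),0,0\big).
\end{equation}
Let $q=P(\rho,S)-P(1,0)$ and $U=(q,u,S)$. Near $0$, the map $W\mapsto U$ is invertible and $\norme{U}_s$ is comparable to $\norme{W}_s$. System \eqref{eq:controlled} with $h=h^\nu$ takes the symmetric form
\begin{equation}\label{eq:sym}
A(U)(\partial_t+\nabla_u)U+\cL U=\rho^{-1}h^\nu ,
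\end{equation}
where
\[
A(U)=\operatorname{diag}\big((\rho\,\partial_\rho P)^{-1},\rho,1\big),\qquad \cL U=(\dv u,\nabla q,0).
\]
Note that $A(0)=I$, and that $\cL$ is skew-symmetric and commutes with $\Lambda$. We compare $U$ with the incompressible approximation
\[
\bar U(t)=\big(\nu^2\pi,\ \nu\nabla\phi,\ 0\big)(\nu t),\qquad \pi=-\partial_\tau\phi-\tfrac12|\nabla\phi|^2 .
\]
Let $X_{t,t'}$ and $\bar X_{t,t'}$ be the flows, from time $t'$ to time $t$, of $u$ and of $\bar u=\nu\nabla\phi(\nu t)$.

\begin{lem}\label{lem:stability}
There are $\eta_0,C>0$, independent of $\nu$, with the following property. Let $I=[t_0,t_1]\subset[0,2n/\nu]$ have length at most $2/\nu$, and assume that
\[
\eta:=\nu^{-1}\norme{U(t_0)-\bar U(t_0)}_s+\nu\leq\eta_0 .
\]
Then the solution of \eqref{eq:sym} exists on $I$, and for $t,t'\in I$ and $x\in M$,
\[
\norme{U(t)-\bar U(t)}_s\leq C\eta\nu,\qquad \dist\big(X_{t,t'}(x),\bar X_{t,t'}(x)\big)\leq C\eta .
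\]
\end{lem}

\begin{proof}
The density of $\bar U$ is $1+O(\nu^2)$, and $\partial_t\bar u+\nabla_{\bar u}\bar u=-\nu^2\nabla\pi(\nu t)$. Hence $\bar U$ solves \eqref{eq:sym} up to an error $O(\nu^3)$ in $H^s$.

Let $V=U-\bar U$. We work on an interval where $\norme{V}_s\leq\nu$. There $\norme{U}_s+\norme{\partial_tU}_{s-1}\leq C\nu$. We subtract the equations for $U$ and $\bar U$. Since $\bar U$, its derivatives and $h^\nu$ are $O(\nu)$ in $H^s$, we get
\[
(\partial_t+\nabla_u)V+A(U)^{-1}\cL V=g,\qquad \norme{g}_s\leq C\nu\norme{V}_s+C\nu^3 .
\]
Applying $\Lambda^s$ gives
\[
(\partial_t+\nabla_u)\Lambda^sV+A^{-1}\cL\Lambda^sV=\Lambda^sg-[\Lambda^s,\nabla_u]V-[\Lambda^s,A^{-1}-I]\cL V .
\]
By Lemma \ref{lem:comm}, the right-hand side is at most $C\nu\norme{V}_s+C\nu^3$ in $L^2$.

Let $\mathcal E=\langle A\Lambda^sV,\Lambda^sV\rangle^{1/2}$, which is comparable to $\norme{V}_s$. We take the scalar product of the last equation with $A\Lambda^sV$, after the usual mollification. The term with $\cL$ disappears, and the derivatives of $A$ and $u$ are $O(\nu)$ in $L^\infty$. Therefore
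\[
\mathcal E'\leq C\nu\,\mathcal E+C\nu^3 .
\]
Since $\nu|I|\leq2$, Gronwall's lemma yields $\norme{V(t)}_s\leq C(\norme{V(t_0)}_s+\nu^2)=C\eta\nu$. For small $\eta_0$, this is less than $\nu/2$. By continuity and Lemma \ref{lem:hyp}, the solution exists and obeys this bound on all of $I$.

Finally, $\bar u$ has Lipschitz constant $O(\nu)$ and $|u-\bar u|\leq C\eta\nu$. A second use of Gronwall's lemma gives the estimate for the flows.
\end{proof}

\subsection{Sweeping to reduce to the potential flows}\label{sec:sweep}

We say that an open set $O\subset M$ is \emph{clean} for a state $W$ if $S=0$ on $O$ and $u=\nabla\varphi$ on $O$ for some single-valued function $\varphi:O\to\R$. The set $O$ need not be connected. A state is potential exactly when $M$ is clean. The first lemma is Kelvin's theorem.

\begin{lem}\label{lem:kelvin}
Let $W$ be a $C^1$ solution of \eqref{eq:controlled} with $h_2=h_3=0$. If $O$ is clean at time $t'$, then $X_{t,t'}(O)$ is clean at time $t$.
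\end{lem}

\begin{proof}
The entropy is transported, so it vanishes on $X_{t,t'}(O)$. On this set $\partial_tu+\nabla_uu=-\nabla H(\rho)$, where $H'(\rho)=\partial_\rho P(\rho,0)/\rho$. Let $u^\flat$ be the one-form associated with $u$. On $O$,
\[
\frac{\mathrm d}{\mathrm dt}X_{t,t'}^*u^\flat=\mathrm d\Big(\big(\tfrac12|u|^2-H(\rho)\big)\circ X_{t,t'}\Big).
\]
So $X_{t,t'}^*u^\flat$ remains exact on $O$.
\end{proof}

The second lemma enlarges a clean set by modifying the state inside $\omega$.

\begin{lem}\label{lem:surgery}
Let $O$ be a finite, possibly empty, union of smooth domains. Let $O'\Subset O$ and $O''\Subset\omega$ be open. There are $C>0$ and a compact set $K\subset\omega$ with the following property. For every $W\in H^s$ for which $O$ is clean, there is $W^+\in H^s$ such that
\[
W^+=W\ \text{outside }K,\qquad \rho^+=\rho,\qquad \norme{W^+}_s\leq C\norme{W}_s,
\]
and $O'\cup O''$ is clean for $W^+$. If $S=0$, then $S^+=0$.
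\end{lem}

\begin{proof}
Let $u=\nabla\varphi$ on $O$. We normalize $\varphi$ to have zero mean on each of the finitely many components of $O$. Each component is a connected finite union of smooth domains, so Poincar\'e's inequality gives $\norme{\varphi}_{L^2(O)}\leq C\norme{u}_0$. Fix $\kappa\in C_c^\infty(O)$ equal to $1$ on $O'$. Since $\Delta\varphi=\dv u$ in $O$, interior regularity gives $\norme{\kappa\varphi}_{s+1}\leq C\norme{u}_s$.

Fix $\beta\in C_c^\infty(\omega)$ equal to $1$ on $O''$, let $K=\supp\beta$, and set
\[
\rho^+=\rho,\qquad u^+=(1-\beta)u+\beta\nabla(\kappa\varphi),\qquad S^+=(1-\beta)S .
\]
On $O'$ we have $u=\nabla(\kappa\varphi)$ and $S=0$. On $O''$ we have $\beta=1$. Hence $u^+=\nabla(\kappa\varphi)$ and $S^+=0$ on $O'\cup O''$.
\end{proof}

\begin{prop}\label{prop:sweep}
There are $\mu,\nu_0,C>0$ and a compact set $K_2\subset\omega$ with the following property. Let $0<\nu\leq\nu_0$ and $\norme{W_0}_s\leq\mu\nu$. Then $W_0$ is joined to a potential state by a controlled trajectory on $[0,2n/\nu]$ such that:
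\begin{enumerate}
\item[i)] $|W(t)|_s\leq C\nu$ and $\supp h(t)\subset K_2$ for all $t$;
\item[ii)] $h=h^\nu$ outside $n$ time intervals of length at most $1$;
\item[iii)] $\int_M\rho$ is constant;
\item[iv)] if $S_0=0$, then $S\equiv0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: A solution with jumps.} For $0\leq k\leq 2n$ and $0\leq i\leq n$, set
\[
O_j^k=B\Big(x_j,\Big(2-\frac{k}{2n}\Big)r_j\Big),\qquad \cO_i^k=\bigcup_{j\leq i}O_j^k .
\]
Then $\cO_0^k=\emptyset$, $\cO_i^{k+1}\Subset\cO_i^k$ and $\cO_n^{2n}=M$. Let $t_i=(2i-1)/\nu$. Note that $\bar U$ vanishes at $t=0$ and at each $t_i$.

We start from $W_0$ and solve \eqref{eq:controlled} with $h=h^\nu$. At time $t_i$, we replace the state by the state $W^+$ of Lemma \ref{lem:surgery}, with
\begin{equation}\label{eq:sets}
O=\Phi_i(\cO_{i-1}^{2i-1}),\qquad O'=\Phi_i(\cO_{i-1}^{2i}),\qquad O''=\Phi_i(O_i^{2i}).
\end{equation}
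These sets do not depend on $\nu$ or on $W_0$, and $O''\Subset\omega$ by \eqref{eq:visit}.

We claim that, if $\mu$ and $\nu_0$ are small, the construction can be carried out, and that just after time $t_i$,
\begin{equation}\label{eq:induction}
\Phi_i(\cO_i^{2i})\ \text{is clean},\qquad \norme{U}_s\leq C_i(\mu+\nu)\nu ,
\end{equation}
where $C_i$ does not depend on $\mu$, $\nu$ or $W_0$.

For $i=1$, the set $O$ is empty, and \eqref{eq:induction} follows from Lemmas \ref{lem:stability} and \ref{lem:surgery}. Assume \eqref{eq:induction} for some $i<n$. Lemma \ref{lem:stability} applies on $[t_i,t_{i+1}]$, with $\eta\leq(C_i+1)(\mu+\nu)$. It shows that $X_{t_i,t_{i+1}}$ is within distance $C\eta$ of
\[
\bar X_{t_i,t_{i+1}}=\Phi_i\circ\Phi_{i+1}^{-1}.
\]
The latter map sends $\Phi_{i+1}(\cO_i^{2i+1})$ onto $\Phi_i(\cO_i^{2i+1})\Subset\Phi_i(\cO_i^{2i})$. Hence, for small $\mu+\nu$,
\[
\Phi_{i+1}(\cO_i^{2i+1})\subset X_{t_{i+1},t_i}\big(\Phi_i(\cO_i^{2i})\big).
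\]
By Lemma \ref{lem:kelvin}, the left-hand side is clean just before $t_{i+1}$. It is the set $O$ of \eqref{eq:sets} at step $i+1$. So Lemma \ref{lem:surgery} applies and gives \eqref{eq:induction} for $i+1$.

The $n$ steps impose finitely many smallness conditions on $\mu$ and $\nu_0$, which proves the claim. After $t_n$ the whole of $M$ is clean. By Lemmas \ref{lem:stability} and \ref{lem:kelvin}, the solution continues up to time $2n/\nu$ and remains potential. Throughout, $\norme{W}_s\leq C\nu$. Away from the jumps, the equations then give $|W|_s\leq C\nu$.

\emph{Step 2: Removal of the jumps.} Let $K\subset\omega$ be the union of the $n$ compact sets given by Lemma \ref{lem:surgery}. Fix $\ell\in(0,1]$ such that the closed $2\ell$-neighbourhood $K'$ of $K$ lies in $\omega$. If $\nu_0$ is small, $h^\nu$ vanishes on $[t_i,t_i+\ell]$.

On this interval, let $W^-$ and $W^+$ be the solutions of \eqref{eq:euler} starting from the states before and after the jump. By Lemma \ref{lem:stability}, both exist and satisfy $|W^\pm|_s\leq C\nu$. By the finite speed of propagation (Lemma \ref{lem:hyp}), they coincide outside $K'$. Take $\vartheta\in C^\infty([0,\ell];[0,1])$ equal to $0$ near $0$ and to $1$ near $\ell$. We redefine
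\[
W(t)=W^-(t)+\vartheta(t-t_i)\big(W^+(t)-W^-(t)\big),\qquad t\in[t_i,t_i+\ell],
\]
and we define $h$ there by \eqref{eq:controlled}. Outside $K'$, $W$ solves \eqref{eq:euler}. Hence $h$ is supported in $K'$. The result is a controlled trajectory satisfying i) and ii).

The source $\nu\Delta\phi$ has zero mean, the jumps do not change $\rho$, and $W^-$ and $W^+$ have the same constant mass. This gives iii). None of the operations creates entropy, which gives iv).
\end{proof}

\subsection{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{th:main1}]
\emph{Step 1: Construction of the trajectory.} Set
\[
\nu=\frac{\norme{W_0}_s+\norme{W_1}_s}{\mu}+\frac{8n}{T}.
\]
We choose $\delta$ small and $T_0\geq4T_1$ large, so that $\nu\leq\nu_0$ and $C\nu\leq\delta_1$, with $C$ as in Proposition \ref{prop:sweep}.

Proposition \ref{prop:sweep}, followed by Proposition \ref{prop:potential}, steers $W_0$ to $0$ in time $2n/\nu+T_1\leq T/2$. We do the same for $(\rho_1-1,-u_1,S_1)$ and reverse time. This steers $0$ to $W_1$. Between the two pieces, we stay at rest. We obtain a controlled trajectory on $[0,T]$ from $W_0$ to $W_1$, with $|W|_s\leq C\nu$.

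Let $J\subset[0,T]$ be the union of the $2n$ short intervals from Proposition \ref{prop:sweep} and the two intervals on which Proposition \ref{prop:potential} is used. Then $|J|\leq2n+2T_1$, and $h_2=h_3=0$ outside $J$. Together with \eqref{eq:hW}, this proves \eqref{eq:bound}. Statement a) follows from iv) and Proposition \ref{prop:potential}.

\emph{Step 2: Elimination of the mass source.} We now assume the hypotheses of b), and use the method of fictitious controls (see for instance \cite{ACO17}). Fix $\beta\in C_c^\infty(\omega)$ with $\int_M\beta=1$. Let $\cB$ be the operator of Lemma \ref{lem:bog} for the compact set $K_1\cup K_2\cup\supp\beta$. Put $m(t)=\int_M(\rho(t)-1)$, so that $m'=\int_Mh_1$. Define
\[
\tilde\rho=\rho-m\beta,\qquad \tilde\rho\,\tilde u=\rho u-\cB(h_1-m'\beta),\qquad \tilde S=S .
\]
Then $\partial_t\tilde\rho+\dv(\tilde\rho\tilde u)=0$. By \eqref{eq:hW}, the new state $\tilde W$ belongs to $C([0,T];H^s)\cap C^1([0,T];H^{s-1})$, and
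\[
\norme{\tilde W}_s+\norme{\partial_t\tilde W}_{s-1}\leq C\nu .
\]
After decreasing $\delta$ and increasing $T_0$, we have $\tilde\rho\geq1/2$. The state $\tilde W$ equals $W$ outside a compact subset of $\omega$. It also equals $W$ for $t$ near $0$ and $T$, since $m$ and $h_1$ vanish there.

Define $\tilde h_2$ and $\tilde h_3$ by the last two equations of \eqref{eq:controlled}. They are compactly supported in $(0,T)\times\omega$ and are $O(\nu)$ in $H^{s-1}$. If $S\equiv0$, then $\tilde h_3=0$. The contribution of $J$ to the integral in \eqref{eq:bound} is $O(\nu)$.

Outside $J$ we have $m=0$, by iii). So $\tilde\rho=\rho$ there, and $w:=\tilde u-u=-\rho^{-1}\cB h_1$. This field vanishes except during the two sweeps, whose total duration is $4n/\nu$. During the sweeps, \eqref{eq:source} gives $\norme{w}_s\leq C\nu$ and $\norme{\partial_tw}_{s-1}\leq C\nu^2$. Hence
\[
\tilde h_2=\partial_tw+\nabla_uw+\nabla_w\tilde u,\qquad \tilde h_3=w\cdot\nabla S
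\]
are $O(\nu^2)$ in $H^{s-1}$. Their integral over the sweeps is $O(\nu)$, so \eqref{eq:bound} still holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
We apply Theorem \ref{th:main1} in time $T/\eps\geq T_0$ to the states $\eps(a_j,v_j,\theta_j)$, the sum of whose norms is at most $\eps R\leq\delta$. The right-hand side of \eqref{eq:bound} is at most $C\eps(R+1/T)$. We set
\[
(a,v,\theta)(t)=\eps^{-1}W(t/\eps),\qquad k_1(t)=\eps^{-1}h_1(t/\eps),\qquad (k_2,k_3)(t)=\eps^{-2}(h_2,h_3)(t/\eps).
\]
These functions solve \eqref{eq:mach}. Dividing \eqref{eq:bound} by $\eps$ gives the stated bound.
\end{proof}

\section{Comments and open problems}

\subsection{The geometric control condition}

Proposition \ref{prop:sweep} shows that the vorticity and the entropy can be removed from any nonempty open set. Assumption \ref{ass:gcc} serves only for the sound waves. It is the natural condition for the wave equation \cite{BLR92}, but we do not know whether it is necessary for the nonlinear system. A flow bends the rays of sound, and on a flat torus it might drive all of them into a small ball. We expect a different answer near a hyperbolic closed geodesic, which persists under small perturbations.

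\subsection{Domains with walls}

Remark \ref{rmk:main1} covers bounded domains controlled on the whole boundary. We have not treated domains in which a part of the boundary is an impermeable wall. The operation of Lemma \ref{lem:surgery} would have to respect the compatibility conditions at the wall. More seriously, the proof of Lemma \ref{lem:gramian} relies on Egorov's theorem, which is not available in this form near a boundary.

\subsection{Other uniform estimates in the low Mach number limit}

In Theorem \ref{th:main2}, the force and the heat source are uniformly bounded in $L^1$ in time. A part of them acts on intervals of length $O(\eps)$, so we do not obtain a uniform bound in $L^\infty$. Also, the entropy $S=\eps\theta$ is of the order of the Mach number. Uniform controllability for entropy variations of order one, which is the regime of \cite{MS01}, remains open.

\appendix

\section{Construction of the sweeping flows}

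The following lemma is a version of a construction of Coron \cite{Cor96}. We include its proof for completeness.

\begin{lem}\label{lem:coron}
Let $\omega\subset M$ be a nonempty open set and let $x\in M$. There is $\phi\in C_c^\infty((0,1)\times M)$, with $\Delta\phi$ supported in $(0,1)\times\omega$, such that the flow of $\nabla\phi$ from time $0$ to time $1$ sends $x$ into $\omega$.
\end{lem}

\begin{proof}
If $x\in\omega$, take $\phi=0$. Otherwise, fix a small closed ball $\omega_0\subset\omega$, and let
\[
\mathcal H=\{\varphi\in C^\infty(M):\supp\Delta\varphi\subset\omega_0\}.
\]
We claim that $\{\nabla\varphi(y):\varphi\in\mathcal H\}=T_yM$ for every $y\notin\omega_0$.

Let $\xi\in T_yM$ be orthogonal to this subspace. The distribution $\varphi\mapsto\xi\cdot\nabla\varphi(y)$ vanishes on constants, so it equals $\Delta\Theta$ for some distribution $\Theta$. Any smooth function $g$ with zero mean and support in $\omega_0$ is of the form $\Delta\varphi$ with $\varphi\in\mathcal H$. Thus $\langle\Theta,g\rangle=0$ for all such $g$, and $\Theta$ is constant inside $\omega_0$. Now $\Theta$ is harmonic in $M\setminus\{y\}$, which is connected because $d\geq2$. By unique continuation \cite{Aro57}, $\Theta$ is constant on this set. Up to a constant, $\Theta$ is therefore a finite combination of derivatives of the Dirac mass at $y$. The Laplacian of a nonzero such combination has order at least two, whereas $\Delta\Theta$ has order at most one. Hence $\xi=0$, which proves the claim.

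The set $M\setminus\omega_0$ is connected. Choose in it a smooth path $\gamma:[0,1]\to M\setminus\omega_0$ from $x$ to a point of $\omega$, constant near $0$ and near $1$. By the claim and compactness, there are $\varphi_1,\dots,\varphi_N\in\mathcal H$ whose gradients span the tangent space at every point of $\gamma$. Let $(a_1,\dots,a_N)(\tau)$ be the solution of least norm of
\[
\sum_ja_j(\tau)\nabla\varphi_j(\gamma(\tau))=\gamma'(\tau).
\]
It is smooth and vanishes near $0$ and $1$. The function $\phi=\sum_ja_j(\tau)\varphi_j$ has the required properties, since $\gamma$ is an integral curve of $\nabla\phi$.
\end{proof}

\section{Some classical results}\label{app:tools}

We use that powers of $\Lambda$ and $D$ are classical pseudodifferential operators. We also use Egorov's theorem: if $Q\in\Psi^0$ is scalar, then $e^{i\tau D}Qe^{-i\tau D}$ is a smooth family in $\Psi^0$, whose principal symbol is that of $Q$ composed with the geodesic flow. See \cite{Tay81} for both facts.

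\begin{lem}\label{lem:comm}
Let $s>d/2+1$ and $0\leq m\leq s$. Let $Q\in\Psi^m$ act between functions or vector fields. For every scalar function $b$ and every vector field $u$,
\[
\norme{[Q,b]w}_{s-m}\leq C\norme{b}_s\norme{w}_{s-1},\qquad \norme{[Q,\nabla_u]w}_{s-m}\leq C\norme{u}_s\norme{w}_s .
\]
The constant is uniform for $Q$ in a bounded subset of $\Psi^m$.
\end{lem}

\begin{proof}
For $m>0$ and $r\geq0$, the Kato-Ponce estimate in the form of \cite[Section 3.6]{Tay91} reads
\[
\norme{[Q,b]w}_r\leq C\big(\norme{b}_{\mathrm{Lip}}\norme{w}_{r+m-1}+\norme{b}_{r+m}\norme{w}_{L^\infty}\big).
\]
With $r=s-m$ and the Sobolev embedding, this gives the first bound. For $m=0$, we write $\Lambda[Q,b]=[\Lambda Q,b]-[\Lambda,b]Q$ and use the case $m=1$.

For the second bound, choose finitely many smooth vector fields $Y_j$ such that $u=\sum_j(u\cdot Y_j)Y_j$ for all $u$. Then
\[
[Q,\nabla_u]=\sum_j[Q,u\cdot Y_j]\nabla_{Y_j}+\sum_j(u\cdot Y_j)[Q,\nabla_{Y_j}].
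\]
The first sum is covered by the first bound. In the second, $[Q,\nabla_{Y_j}]\in\Psi^m$ because $\nabla_{Y_j}$ has a scalar principal symbol.
\end{proof}

\begin{lem}[\cite{RT74,BLR92}]\label{lem:obs}
Suppose that the open set $\omega'$ meets every geodesic segment of length $L$, and let $I$ be a bounded interval of length greater than $L$. Then every solution of $\partial_t^2\sigma=\Delta\sigma$ with data in $L^2\times H^{-1}$ satisfies
\[
\norme{\sigma(0)}_0^2+\norme{\partial_t\sigma(0)}_{-1}^2\leq C\int_I\int_{\omega'}|\sigma|^2 .
\]
\end{lem}

\begin{lem}[\cite{Maj84}, {\cite[Chapter 16]{Tay11}}]\label{lem:hyp}
Let $s>d/2+1$ and let $h$ be smooth. For small initial data in $H^s$, system \eqref{eq:controlled} has a unique local solution in $C(H^s)\cap C^1(H^{s-1})$. It can be continued, in both directions of time, as long as its $H^s$ norm stays small.

If two such small solutions of \eqref{eq:euler} coincide at time $t_0$ outside a closed set $K$, then at time $t\geq t_0$ they coincide outside the closed $2(t-t_0)$-neighbourhood of $K$.
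\end{lem}

\begin{lem}\label{lem:bog}
Let $\omega$ be open and connected, and let $K\subset\omega$ be compact. There is a linear operator $\cB$, defined on the functions $g\in L^2$ with zero mean and support in $K$, with the following properties: $\dv\cB g=g$; the field $\cB g$ is supported in a fixed compact subset of $\omega$; and $\norme{\cB g}_{r+1}\leq C_r\norme{g}_r$ for all $r\geq0$.
\end{lem}

\begin{proof}
In a Euclidean ball this is Bogovski\u{\i}'s operator \cite{CM10}. The case of a coordinate ball follows after multiplication by the volume density. In general, cover $K$ by finitely many coordinate balls, relatively compact in $\omega$, whose union is connected. Split $g$ by a partition of unity. Add to the pieces multiples of fixed smooth functions supported in the overlaps, so that each piece has zero mean and the sum is unchanged. Then apply the local operators.
\end{proof}

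{\small
\begin{thebibliography}{HSLB20}

\bibitem[ABH18]{ABH18} T. Alazard, P. Baldi and D. Han-Kwan. Control of water waves. \emph{J. Eur. Math. Soc.} 20 (2018), 657--745.

\bibitem[ACO17]{ACO17} F. Alabau-Boussouira, J.-M. Coron and G. Olive. Internal controllability of first order quasi-linear hyperbolic systems with a reduced number of controls. \emph{SIAM J. Control Optim.} 55 (2017).

\bibitem[Aro57]{Aro57} N. Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.} 36 (1957).

\bibitem[BLR92]{BLR92} C. Bardos, G. Lebeau and J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem[CF96]{CF96} J.-M. Coron and A. V. Fursikov. Global exact controllability of the 2D Navier-Stokes equations on a manifold without boundary. \emph{Russian J. Math. Phys.} 4 (1996).

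\bibitem[CGW09]{CGW09} J.-M. Coron, O. Glass and Z. Wang. Exact boundary controllability for 1-D quasilinear hyperbolic systems with a vanishing characteristic speed. \emph{SIAM J. Control Optim.} 48 (2009).

\bibitem[CM10]{CM10} M. Costabel and A. McIntosh. On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains. \emph{Math. Z.} 265 (2010).

\bibitem[Cor96]{Cor96} J.-M. Coron. On the controllability of 2-D incompressible perfect fluids. \emph{J. Math. Pures Appl.} 75 (1996).

\bibitem[CRZ14]{CRZ14} F. W. Chaves-Silva, L. Rosier and E. Zuazua. Null controllability of a system of viscoelasticity with a moving control. \emph{J. Math. Pures Appl.} 101 (2014).

\bibitem[DL09]{DL09} B. Dehman and G. Lebeau. Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time. \emph{SIAM J. Control Optim.} 48 (2009).

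\bibitem[EGG16]{EGG16} S. Ervedoza, O. Glass and S. Guerrero. Local exact controllability for the two- and three-dimensional compressible Navier-Stokes equations. \emph{Comm. Partial Differential Equations} 41 (2016).

\bibitem[Gla00]{Gla00} O. Glass. Exact boundary controllability of 3-D Euler equation. \emph{ESAIM Control Optim. Calc. Var.} 5 (2000).

\bibitem[Gla07]{Gla07} O. Glass. On the controllability of the 1-D isentropic Euler equation. \emph{J. Eur. Math. Soc.} 9 (2007).

\bibitem[Gla14]{Gla14} O. Glass. On the controllability of the non-isentropic 1-D Euler equation. \emph{J. Differential Equations} 257 (2014).

\bibitem[HSLB20]{HSLB20} V. Hern\'andez-Santamar\'ia and K. Le Balc'h. Local-controllability of the one-dimensional nonlocal Gray-Scott model with moving controls. arXiv preprint, April 2020.

\bibitem[KM81]{KM81} S. Klainerman and A. Majda. Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids. \emph{Comm. Pure Appl. Math.} 34 (1981).

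\bibitem[LR03]{LR03} T. Li and B. Rao. Exact boundary controllability for quasi-linear hyperbolic systems. \emph{SIAM J. Control Optim.} 41 (2003).

\bibitem[Maj84]{Maj84} A. Majda. \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer, 1984.

\bibitem[Mol19]{Mol19} N. Molina. Local exact boundary controllability for the compressible Navier-Stokes equations. \emph{SIAM J. Control Optim.} 57 (2019).

\bibitem[MRR13]{MRR13} P. Martin, L. Rosier and P. Rouchon. Null controllability of the structurally damped wave equation with moving control. \emph{SIAM J. Control Optim.} 51 (2013).

\bibitem[MS01]{MS01} G. M\'etivier and S. Schochet. The incompressible limit of the non-isentropic Euler equations. \emph{Arch. Ration. Mech. Anal.} 158 (2001).

\bibitem[Ner11]{Ner11} H. Nersisyan. Controllability of the 3D compressible Euler system. \emph{Comm. Partial Differential Equations} 36 (2011).

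\bibitem[RT74]{RT74} J. Rauch and M. Taylor. Exponential decay of solutions to hyperbolic equations in bounded domains. \emph{Indiana Univ. Math. J.} 24 (1974).

\bibitem[Tay81]{Tay81} M. E. Taylor. \emph{Pseudodifferential Operators}. Princeton University Press, 1981.

\bibitem[Tay91]{Tay91} M. E. Taylor. \emph{Pseudodifferential Operators and Nonlinear PDE}. Birkh\"auser, 1991.

\bibitem[Tay11]{Tay11} M. E. Taylor. \emph{Partial Differential Equations III. Nonlinear Equations}, second edition. Springer, 2011.

\bibitem[Yao10]{Yao10} P.-F. Yao. Boundary controllability for the quasilinear wave equation. \emph{Appl. Math. Optim.} 61 (2010).

\bibitem[Zhu20]{Zhu20} H. Zhu. Control of three dimensional water waves. \emph{Arch. Ration. Mech. Anal.} 236 (2020). arXiv:1712.06130.

\bibitem[ZL07]{ZL07} Y. Zhou and Z. Lei. Local exact boundary controllability for nonlinear wave equations. \emph{SIAM J. Control Optim.} 46 (2007).

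\end{thebibliography}}

\end{document}
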